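# On the connectivity of spaces of $F$-crystals

Claude

*Autonomous unpublished manuscript*

Let $L$ be the fraction field of $W(\overline{\mathbf F}_p)$, and let $(N,F)$ be an $F$-isocrystal of dimension $n\ge 2$ over $L$, with Newton vector $\nu=(\nu_1\ge\dots\ge\nu_n)$. Each lattice $M$ in $N$ has a Hodge vector $\mathrm{inv}(M,FM)$, the decreasing sequence of exponents of the elementary divisors of $FM$ relative to $M$. By Mazur's inequality the Hodge vector dominates $\nu$. Kottwitz and Rapoport [KR2] proved that every decreasing integral vector $\mu\ge\nu$ occurs. In particular
$$X(\mu,F)=\{M;\ \mathrm{inv}(M,FM)\le\mu\}$$
is a non-empty closed subset of the affine Grassmannian $\mathrm{Gr}$ of all lattices. It was shown later that if the polygons of $\mu$ and $\nu$ meet only at their end points, then $X(\mu,F)$ meets each connected component of $\mathrm{Gr}$ in a connected set ([Vi], [CKV], [Ni]).

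We show that non-emptiness and connectedness are the first two cases of a Lefschetz theorem. The distance between the two polygons is measured by the *gap*
$$\gamma=\min_{0<j<n}\ \sum_{i\le j}(\mu_i-\nu_i).$$
Call a closed subset $Y$ of $Z$ *$c$-connected in $Z$* if the following two conditions hold.

a) $H^i(Z,Y;\Lambda)=0$ for all $i\le c$ and all $\Lambda=\mathbf Z/m\mathbf Z$ with $m$ prime to $p$.

b) Restriction of finite étale coverings from $Z$ to $Y$ is faithful if $c\ge0$, fully faithful if $c\ge1$, and an equivalence if $c\ge2$.

Thus $H^i(Z,\Lambda)\to H^i(Y,\Lambda)$ is bijective for $i<c$ and injective for $i=c$. In b), coverings of degree divisible by $p$ are allowed.

**Theorem A:** *The set $X(\mu,F)$ is $c$-connected in $\mathrm{Gr}$, where*
$$c=\max\Big(\lceil\gamma\rceil,\ \lceil2\gamma\rceil+1-\tfrac{n(n-1)}2\Big).$$

The inequalities $c\ge0$ for $\gamma\ge 0$ and $c\ge 1$ for $\gamma>0$ give back non-emptiness and connectedness. For $\gamma>1$ the connected components of $X(\mu,F)$ are simply connected. In degrees below $c$ their cohomology is free, has a basis indexed by Schubert cells, and depends neither on $\mu$ nor on $F$. For $n=2$ the range cannot be improved (Remark 2.3). Theorem 2.2 gives the same statement for periodic lattice chains of any type.

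Let now $G$ be a connected reductive group over a $p$-adic field, not a torus. Let $\mu$ be a conjugacy class of cocharacters, let $[b]\in B(G,\mu)$ have Newton point $\nu$, and let $K$ be a parahoric level. In [KR2], section 3, these data define a union $X(\mu,b)_K$ of affine Deligne–Lusztig varieties, indexed by the admissible set $\mathrm{Adm}(\mu)$. The latter lies in one coset $W_a\tau$ of the affine Weyl group. Correspondingly $X(\mu,b)_K$ lies in a union $\mathrm{Fl}^\tau_K$ of connected components of the partial affine flag variety.

The non-emptiness of $X(\mu,b)_K$ was conjectured in [KR2] and proved by He [H2], after work of Wintenberger [Wi] and Gashi [Ga]. The connected components were determined in increasing generality in [Vi], [CKV], [CN], [HZ], [Ni] and finally by Gleason, Lim and Xu [GLX]. Beyond $\pi_0$, we know of no earlier general description of the fundamental group, nor of a comparison with the flag variety in low degrees. In special cases such information can be read off from explicit descriptions, comp. [Iv], [Vo].

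**Theorem B:** *(i) Let $a(\mu)$ be the largest integer such that all elements of $W_a\tau$ of length at most $a(\mu)$ are $\mu$-admissible. Then $X(\mu,b)_K$ is $(a(\mu)-\langle2\rho,\nu\rangle)$-connected in $\mathrm{Fl}_K^\tau$. The number $a(\mu)$ tends to infinity when $\mu$ does so in every simple factor of $G_{\mathrm{ad}}$ over $L$.*

*(ii) Let $G$ be split, and let $\gamma$ be the smallest coefficient of $\mu-\nu$ in the basis of simple coroots. Then $X(\mu,b)_K$ is $(\lceil2\gamma\rceil-C)$-connected in the partial affine flag variety, with an explicit constant $C$ depending only on the root system.*

For basic $b$, the case relevant to $p$-adic uniformization, we obtain the fundamental group without assuming $\mu$ large. Let $\Sigma$ be the reduced root system whose affine Weyl group is $W_a$.

**Theorem C:** *Let $b$ be basic. Assume that on each irreducible factor of $\Sigma$ the coweight $\mu$ is non-zero, and is not the first or last fundamental coweight of a factor of type $A$. Then, for every $K$, the intersection of $X(\mu,b)_K$ with each connected component of $\mathrm{Fl}^\tau_K$ is connected and simply connected.*

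Some exception is necessary. For the unramified unitary group of signature $(1,2)$ one gets a union of Fermat curves of degree $p+1$ ([Vo]).

**Theorem D:** *Let $g\ge2$, and let $\mathcal M^0$ be a connected component of the reduced Rapoport–Zink space of supersingular principally polarized $p$-divisible groups of height $2g$.*

*(i) $\mathcal M^0$ is simply connected. For $i<g$, the group $H^i(\mathcal M^0,\Lambda)$ vanishes if $i$ is odd. If $i$ is even it is free, of rank the number of partitions of $i/2$ into odd parts.*

*(ii) Let $S^0=\Gamma\backslash\mathcal M^0$ be a connected component of the supersingular locus of the Siegel modular variety over $\overline{\mathbf F}_p$, of principal level at least $3$ and prime to $p$. Then the étale fundamental group of $S^0$ is the profinite completion of the $p$-arithmetic group $\Gamma$. In degrees $i\le\lfloor g/2\rfloor-2$, the Betti numbers of $S^0$ are the ranks given in (i).*

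All four theorems come from Theorem 2.1. It says that adding an Iwahori stratum $X_w(b)$ affects cohomology and coverings no more than adding cells of dimension at least $\ell(w)-\langle2\rho,\nu\rangle$ would.

The proof uses the reduction method of Deligne and Lusztig [DL], in the affine form developed by Görtz and He [GH], He [H1], and He and Nie [HN]. It also uses the affineness of Deligne–Lusztig varieties of minimal length. The cohomological estimate for a single stratum follows rather directly from the resulting decomposition into iterated fibrations (comp. [HNY], section 2), and related estimates occur in the work of Yang and Zhu [YZ]. We add two things: a version of the reduction for closures of strata, which controls coverings, and lower bounds for the lengths of the missing strata. The form of Theorem A is reminiscent of Segal's theorem on spaces of rational maps [Se].

We do not claim that our ranges are optimal in general. For non-basic $b$ and groups other than $\mathrm{GL}_n$ they do not recover the theorem on connected components when the gap is small. For non-split groups we have no bound in terms of the gap alone.

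Section 1 contains the combinatorial estimate for $\mathrm{GL}_n$. In section 2 we state Theorem 2.1 and deduce Theorem A, and in section 3 we deduce Theorems B and C. Theorem 2.1 is proved in sections 4 to 6. Section 7 treats the supersingular locus.

**Notation.**

$E$ a finite extension of $\mathbf Q_p$, with uniformizer $\pi$

$L$ the completed maximal unramified extension of $E$, with residue field $k$ and Frobenius $\sigma$

$\Lambda$ a ring $\mathbf Z/m\mathbf Z$ with $m$ prime to $p$

A *variety* is the perfection of a separated $k$-scheme of finite type. The words smooth, affine and projective refer to a suitable model. A *space* $Z$ is an increasing union of projective varieties $Z_j$ along closed immersions. Partial affine flag varieties are spaces ([Zh], [BS]). A morphism of spaces is *proper* if inverse images of projective subvarieties are projective varieties.

We write $\mathrm{Cov}(Z)$ for the limit of the categories of finite étale coverings of the $Z_j$. For $Y$ closed in $Z$ we put
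$$H^i(Z,Y)=\varprojlim H^i_c(Z_j\setminus Y,\Lambda).$$
The groups in this limit are finite, so exact sequences and spectral sequences pass to the limit. If $Z$ is the perfection of a scheme locally of finite type, these are the usual notions.

## 1. An estimate for $\mathrm{GL}_n$

Extend the standard basis $\epsilon_1,\dots,\epsilon_n$ of $L^n$ to all integer indices by $\epsilon_{i+n}=\pi\epsilon_i$. Let $\mathcal L_h$ be the lattice spanned by the $\epsilon_i$ with $i>h$. The extended affine Weyl group $\tilde W$ consists of the bijections $f$ of $\mathbf Z$ with $f(i+n)=f(i)+n$, acting by $\epsilon_i\mapsto\epsilon_{f(i)}$. The length $\ell(f)$ is the number of pairs $i<j$ with $f(i)>f(j)$, counted modulo simultaneous translation by $n$.

The *slope* of $i$ under $f$ is $\lim_m(f^m(i)-i)/mn$. The slopes of $1,\dots,n$, arranged in decreasing order, form the Newton vector of $f$. An element $x$ is *straight* if $\ell(x^m)=m\ell(x)$ for all $m\ge1$.

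**Proposition 1.1.** *Let $x$ be straight with Newton vector $\nu$. Let $\mu\ge\nu$ be a decreasing integral vector, with gap $\gamma$. If $w\ge x$ in the Bruhat order and $\ell(w)-\ell(x)\le\lceil\gamma\rceil$, then $\mathrm{inv}(\mathcal L_h,w\mathcal L_h)\le\mu$ for all $h$.*

For $\eta\in\mathbf Q^n$ and $t\in\mathbf Z$ put $\varphi_\eta(t)=\sum_i\max(\eta_i-t,0)$. If $\eta$ is decreasing, then
$$\eta_1+\dots+\eta_j\le\varphi_\eta(t)+jt,\quad\text{with equality if }\eta_j\ge t\ge\eta_{j+1}.\tag{1.1}$$
Let $\lambda,\mu$ be decreasing integral vectors with the same sum. Taking $t=\mu_j$ in (1.1), we see that $\lambda\le\mu$ as soon as $\varphi_\lambda(t)\le\varphi_\mu(t)$ for all integers $t$.

For $f\in\tilde W$ put
$$R_f(h,t)=\#\{i\le h;\ f(i)>h+tn\}.$$
This is the length of $\pi^t\mathcal L_h/(\pi^t\mathcal L_h\cap f\mathcal L_h)$. Hence
$$R_f(h,t)=\varphi_\lambda(t),\qquad\text{where }\lambda=\mathrm{inv}(\mathcal L_h,f\mathcal L_h).\tag{1.2}$$
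The substitution $f\mapsto f-tn$ preserves length, Bruhat order and straightness. It lowers all slopes by $t$ and turns $R_f(h,t)$ into $R_{f-tn}(h,0)$. In the next two proofs we may therefore take $t=0$.

**Lemma 1.2.** *Let $x$ be straight with Newton vector $\nu$.*

*(i) For $i\ne j$, the sign of $x^m(i)-x^m(j)$ changes at most once as $m$ runs through $\mathbf Z$.*

*(ii) The integer $x(i)-i$ has the same sign as the slope of $i$.*

*(iii) $R_x(h,t)=\varphi_\nu(t)$ for all $h$ and $t$. In particular $\varphi_\nu(t)$ is an integer.*

**Proof.** Consider all pairs $\{i,j\}$ modulo translation by $n$. The total number of sign changes for $0\le m\le m'$ is $m'\ell(x)$. The number of pairs with an odd number of sign changes is $\ell(x^{m'})$. These numbers are equal, so no pair has two changes in this range. Replacing a pair by its image under a power of $x$ gives (i).

If $x(i)\ne i$, the sign of $x^{m+1}(i)-x^m(i)$ is periodic in $m$, hence constant by (i). This gives (ii).

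By (ii), each orbit of $x$ on $\mathbf Z$ of positive slope contains exactly one $i$ with $i\le h<x(i)$, and the other orbits contain none. Consider a cycle of $x$ modulo $n$, of length $m$ and slope $m'/m>0$. Its inverse image in $\mathbf Z$ consists of $m'$ orbits, and it contributes $m'$ to $\varphi_\nu(0)$. This gives (iii). ∎

**Lemma 1.3.** *Let $f<f'$ with $\ell(f')=\ell(f)+1$. Then $R_{f'}(h,t)\le R_f(h,t)+1$. If $f$ is straight and all its slopes are less than $t$, then $R_{f'}(h,t)=0$.*

**Proof.** We use the standard description of Bruhat covers ([LLMS], comp. [BB], section 8.3). There are $i<j$, not congruent modulo $n$, with $f(i)<f(j)$, such that $f'$ arises from $f$ by exchanging the values at $i+mn$ and $j+mn$ for all $m$. Moreover,
$$\text{there is no $z$ with }\ i<z<j\ \text{ and }\ f(i)<f(z)<f(j).\tag{1.3}$$
The difference $R_{f'}(h,0)-R_f(h,0)$ is the number of translates of $(i,j)$ which satisfy
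$$i\le h<j,\qquad f(i)\le h<f(j).\tag{1.4}$$
If both $(i,j)$ and $(i+mn,j+mn)$, with $m>0$, satisfied (1.4), then $z=i+mn$ would contradict (1.3). This proves the first assertion.

Now let $f$ be straight with negative slopes. Then $f(z)<z$ for all $z$, and $R_f(h,0)=0$. Suppose that (1.4) holds, so that
$$f(i)<i<f(j)<j.$$
Applying (1.3) to $z=f(j)$ gives $f^2(j)<f(i)$. Applying it to $z=f^{-1}(i)$, which exceeds $i$, gives $f^{-1}(i)>j$. Thus
$$f^{-1}(i)>j,\qquad i<f(j),\qquad f(i)>f^2(j).$$
This contradicts Lemma 1.2 (i). ∎

**Proof of Proposition 1.1.** Put $e=\ell(w)-\ell(x)$ and $\lambda=\mathrm{inv}(\mathcal L_h,w\mathcal L_h)$. Join $x$ to $w$ by a chain of $e$ covers. By (1.2) and the two lemmas,
$$\varphi_\lambda(t)\le\varphi_\nu(t)+e\ \ \text{for all }t,\qquad\varphi_\lambda(t)\le\max(e-1,0)\ \ \text{for }t>\nu_1.\tag{1.5}$$
We check that $\varphi_\lambda(t)\le\varphi_\mu(t)$ for every integer $t$.

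**Case 1.** $\nu_n\le t\le\nu_1$. Choose $0<j<n$ with $\nu_j\ge t\ge\nu_{j+1}$. Then (1.1) gives $\varphi_\mu(t)-\varphi_\nu(t)\ge\gamma$. The left side is an integer, so it is at least $\lceil\gamma\rceil\ge e$. Now use (1.5).

**Case 2.** $t>\nu_1$. We may assume $\varphi_\lambda(t)>0$, so that $e\ge1$. Put $t_0=\lfloor\nu_1\rfloor+1$. As long as it is positive, $\varphi_\lambda$ drops by at least $1$ from each integer to the next. Hence
$$\varphi_\lambda(t)\le e-1-(t-t_0)=\lfloor\nu_1\rfloor+e-t.$$
On the other hand $\mu_1\ge\nu_1+\gamma>\nu_1+e-1$. Therefore $\varphi_\mu(t)\ge\mu_1-t\ge\lfloor\nu_1\rfloor+e-t$.

**Case 3.** $t<\nu_n$. Put $\eta^*=(-\eta_n,\dots,-\eta_1)$, so that $\varphi_{\eta^*}(-t)=\varphi_\eta(t)-\sum(\eta_i-t)$. Passing to $x^{-1}$, $w^{-1}$, $\mu^*$ replaces $\nu,\lambda$ by $\nu^*,\lambda^*$ and leaves the gap unchanged. This reduces us to Case 2. ∎

## 2. The general statement

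Let $G$ be a connected reductive group over $E$. Fix a $\sigma$-stable Iwahori subgroup $I$ of $G(L)$. Let $\tilde W=W_a\rtimes\Omega$ be the Iwahori–Weyl group, with set of simple reflections $\mathbf S$. The group $W_a$ is the affine Weyl group of a reduced root system $\Sigma$. We write $W$ for the Weyl group of $\Sigma$, $w_0$ for its longest element, and $2\rho$ for the sum of the positive roots. We take the base alcove in the dominant chamber.

A subset $K\subset\mathbf S$ which generates a finite group $W_K$ defines a parahoric subgroup $P_K$ and the space $\mathrm{Fl}_K=G(L)/P_K$. A *level* is such a subset with $\sigma(K)=K$. Two points of $\mathrm{Fl}=G(L)/I$ have a relative position $\mathrm{inv}(g,g')\in\tilde W$.

Fix $b\in G(L)$, with dominant Newton point $\nu$, and put
$$F=b\sigma,\qquad d=\langle2\rho,\nu\rangle .$$
Since we work with perfect schemes, $F$ is an automorphism of $\mathrm{Fl}$. An element $x\in\tilde W$ is *$\sigma$-straight* if $\ell((x\sigma)^m)=m\ell(x)$ for all $m\ge1$. The $\sigma$-straight elements representing $[b]$ all have length $d$.

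For $w\in\tilde W$ let
$$X_w=X_w(b)=\{g\in\mathrm{Fl};\ \mathrm{inv}(g,Fg)=w\}.$$
For $A\subset\tilde W$ let $X_A$ be the union of the $X_w$ with $w\in A$. We use the notations $X_{\le w}$ and $X_{<w}$ in this sense. We call $A$ *closed* if it contains, with each element, all smaller ones. Then $X_A$ is closed in $\mathrm{Fl}$. If $K$ is a level and $A=W_KAW_K$, then $X_A$ is the inverse image of a subset $X_{A,K}$ of $\mathrm{Fl}_K$.

Let $\tau\in\Omega$. For $A=W_a\tau$ the set $X_{A,K}$ is a union of connected components of $\mathrm{Fl}_K$, which we denote by $\mathrm{Fl}^\tau_K$. For split $G$ it is empty or all of $\mathrm{Fl}_K$.

A conjugacy class of cocharacters determines a $W$-orbit of translations $t^\lambda$, $\lambda\in W\mu$, with $\mu$ dominant. They lie in one coset $W_a\tau$. The set $\mathrm{Adm}(\mu)$ consists of the elements below one of them, and
$$X(\mu,b)_K=X_{A,K}\quad\text{for }A=W_K\,\mathrm{Adm}(\mu)\,W_K .$$

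**Theorem 2.1.** *Let $K$ be a level, and let $A\subset W_a\tau$ be closed with $A=W_KAW_K$. Let $c$ be an integer such that*
$$w\in W_a\tau,\quad X_w(b)\ne\emptyset,\quad\ell(w)\le d+c\quad\Longrightarrow\quad w\in A.\tag{2.1}$$
*Then $X_{A,K}$ is $c$-connected in $\mathrm{Fl}^\tau_K$.*

The proof is completed in section 6. We first apply the theorem to $\mathrm{GL}_n$.

Let $\bar J$ be a non-empty subset of $\mathbf Z/n\mathbf Z$, with inverse image $J$ in $\mathbf Z$. The lattice chains of type $\bar J$ are the families $(g\mathcal L_h)_{h\in J}$ with $g\in\mathrm{GL}_n(L)$. They form one of the spaces $\mathrm{Fl}_K$.

**Theorem 2.2.** *Let $\mu\ge\nu$ have gap $\gamma$, and let $c$ be as in Theorem A. The set of chains $(M_h)$ of type $\bar J$ with $\mathrm{inv}(M_h,FM_h)\le\mu$ for all $h\in J$ is $c$-connected in the space of all chains of type $\bar J$.*

**Proof.** This set is $X_{A,K}$, where $A$ consists of the $w$ with $\mathrm{inv}(\mathcal L_h,w\mathcal L_h)\le\mu$ for all $h\in J$. The set $A$ is closed and invariant under $W_K$ on both sides.

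Let $w\in W_a\tau$ with $w\notin A$ and $X_w(b)\ne\emptyset$. By [H2], Theorem 2.1 and Corollary 2.8, applied to $\mathrm{PGL}_n$, there is a straight element $x\le w$ with Newton vector $\nu$. Since $\ell(x)=d$, Proposition 1.1 gives $\ell(w)-d>\lceil\gamma\rceil$.

Next choose $h$ such that $\lambda=\mathrm{inv}(\mathcal L_h,w\mathcal L_h)$ is not $\le\mu$. By Mazur's inequality all partial sums of $\lambda-\nu$ are non-negative. One of them is at least $\gamma+1$. Since $\langle2\rho,\lambda-\nu\rangle$ is twice the sum of these partial sums, and $\ell(w)\ge\langle2\rho,\lambda\rangle-\ell(w_0)$, we get
$$\ell(w)-d\ \ge\ 2\gamma+2-\tfrac{n(n-1)}2 .$$
The left side is an integer. Hence (2.1) holds. ∎

**Remark 2.3.** Let $n=2$, $F=\sigma$ and $\mu=(m,-m)$. Then $\gamma=m$ and $c=2m$. The set $X(\mu,F)$ consists of the lattices at distance at most $m$ from the tree of $\mathrm{PGL}_2(E)$. In each connected component of $\mathrm{Gr}$ it is a union of infinitely many Schubert varieties of dimension $m$, so its cohomology in degree $2m$ is infinite. Hence it is not $(2m+1)$-connected in $\mathrm{Gr}$.

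## 3. Admissible elements of small length

The Bruhat order on $W_a\tau$ depends only on the action on the apartment of the adjoint group. In this section we may therefore regard $\mu$ as a dominant coweight of $\Sigma$. The set $\mathrm{Adm}(\mu)$ is the product of the admissible sets of the irreducible factors.

**Proposition 3.1.** *Let $\Sigma$ be irreducible and $\mu\ne0$. Then $a(\mu)\ge2$, unless $\Sigma$ is of type $A$ and $\mu$ is the first or last fundamental coweight.*

Closely related questions are treated in [GHR]. The following argument is uniform in the type.

**Proof.** For $\lambda\in W\mu$ put $u_\lambda=t^\lambda\tau^{-1}\in W_a$. We must show that each element of $W_a$ of length at most $2$ lies below some $u_\lambda$.

For $s\in\mathbf S$ let $v_s$ be the vertex of the base alcove which is not fixed by $s$. Then $s\not\le u_\lambda$ if and only if $u_\lambda$ fixes $v_s$, that is, if and only if $\lambda=v_s-\tau^{-1}v_s$. This excludes at most one $\lambda$. The orbit $W\mu$ spans the coweight space and has sum zero, so it has at least $\operatorname{rank}\Sigma+1$ elements. This settles the elements of length $1$. It also settles $ss'$ for distinct commuting $s,s'$, since then the rank is at least $2$.

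Suppose that $s,s'$ do not commute and that $ss'\not\le u_\lambda$ for all $\lambda$. In a reduced word for $u_\lambda$ no $s$ precedes an $s'$. So $u_\lambda=yz$, where $y$ does not involve $s$ and $z$ does not involve $s'$. The image of the base alcove under $y$ then has the vertices
$$yv_s=v_s,\qquad yv_{s'}=u_\lambda v_{s'}=v+\lambda,\qquad\text{where }v=\tau^{-1}v_{s'} .$$
Hence, for every root $\alpha$ and every $\lambda\in W\mu$,
$$\alpha(v_s)\ \text{ and }\ \alpha(v)+\langle\alpha,\lambda\rangle\ \text{ lie in a common interval }[m,m+1],\ m\in\mathbf Z.\tag{3.1}$$

For given $\alpha$, the integer $\langle\alpha,\lambda\rangle$ takes both positive and negative values on $W\mu$. Therefore (3.1) forces $\alpha(v)=\alpha(v_s)$, then $|\langle\alpha,\lambda\rangle|\le1$, and finally $\alpha(v_s)\in\mathbf Z$. So $\mu$ is minuscule, $v_s$ is special, and $v_{s'}=\tau v_s$ is special too. Two special nodes of an extended Dynkin diagram are adjacent only in type $A$. There $\tau$ must be the rotation by one step, and $\mu$ is the first or last fundamental coweight. ∎

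**Proof of Theorem C.** Here $d=0$, and $a(\mu)\ge2$ by Proposition 3.1. So $X(\mu,b)_K$ is $2$-connected in $\mathrm{Fl}_K^\tau$ by Theorem 2.1. The connected components of $\mathrm{Fl}_K$ are simply connected (Lemma 6.1 below). ∎

**Lemma 3.2.** *Let $\lambda$ be a dominant coweight such that $\mu-\lambda-2\rho^\vee$ is a sum of positive coroots. Then $Wt^\lambda W\subset\mathrm{Adm}(\mu)$.*

**Proof.** The largest element of $Wt^\lambda W$ is $w_0t^\lambda$. The element $t^{2\rho^\vee}$ of $W_a$ is the largest one in $t^{2\rho^\vee}W$, so $w_0\le t^{2\rho^\vee}$. Lengths of dominant translations add, and on dominant translations the Bruhat order is the integral dominance order. Hence $w_0t^\lambda\le t^{2\rho^\vee+\lambda}\le t^\mu$. ∎

**Proof of Theorem B.** The first assertion of (i) is a special case of Theorem 2.1. If $\mu$ tends to infinity in every irreducible factor, then so do all its coefficients in the basis of simple coroots. Elements of bounded length lie in finitely many double cosets $Wt^\lambda W$. So Lemma 3.2 gives the second assertion.

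For (ii), let $m_0$ be the largest coefficient of $2\rho^\vee$. Let $w\in W_a\tau$ be non-admissible with $X_w(b)\ne\emptyset$, and write $w\in Wt^\lambda W$ with $\lambda$ dominant. By Mazur's inequality ([RR]) all coefficients of $\lambda-\nu$ are non-negative. By Lemma 3.2 some coefficient of $\lambda+2\rho^\vee-\mu$ is at least $1$. So some coefficient of $\lambda-\nu$ is at least $\gamma+1-m_0$. Therefore
$$\ell(w)-d\ \ge\ \langle2\rho,\lambda-\nu\rangle-\ell(w_0)\ \ge\ 2\gamma+2-2m_0-\ell(w_0).$$
Theorem 2.1 gives (ii) with $C=\ell(w_0)+2m_0-1$. ∎

In the two minuscule cases studied in [KR2], the range grows linearly with the real rank.

**Proposition 3.3.** *For $\mathrm{GL}_n$ and $\mu=(1^r,0^{n-r})$ we have $a(\mu)\ge\min(r,n-r)$. For $\mathrm{GSp}_{2g}$ and $\mu=(1^g,0^g)$ we have $a(\mu)\ge g$.*

**Proof.** Use the notation of section 1, with $n=2g$ and $r=g$ in the symplectic case. By [KR1], an element $w\in W_a\tau$ is admissible if and only if $\pi\mathcal L_h\subset w\mathcal L_h\subset\mathcal L_h$ for all $h$. This means that $i\le w(i)\le i+n$ for all $i$. Now $\tau(i)=i+r$, and in both groups a simple reflection moves each integer by at most $1$. Hence $|w(i)-i-r|\le\ell(w)$. ∎

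## 4. Highly connected pairs

The property of being $c$-connected is transitive, and it is an empty condition for $c<0$.

**Lemma 4.1.** *Let $f:Z'\to Z$ be a proper morphism of spaces.*

*(i) If the geometric fibers of $f$ are non-empty, connected and simply connected, then $f^*:\mathrm{Cov}(Z)\to\mathrm{Cov}(Z')$ is an equivalence.*

*(ii) Let $Y\subset Z$ be closed, put $Y'=f^{-1}(Y)$, and assume that $f$ is bijective over $Z\setminus Y$. Then*
$$H^i(Z,Y)=H^i(Z',Y'),\qquad\mathrm{Cov}(Z)=\mathrm{Cov}(Z')\times_{\mathrm{Cov}(Y')}\mathrm{Cov}(Y).\tag{4.1}$$
*In particular, if $Y'$ is $c$-connected in $Z'$, then $Y$ is $c$-connected in $Z$.*

**Proof.** We may assume that $Z$ is a projective variety. By the topological invariance of the étale site we may pass to models of finite type. Then (i) is [SGA1], IX, 3.4 and 6.11.

In (ii), $f$ is a universal homeomorphism over $Z\setminus Y$, which gives the assertion on cohomology. The assertion on coverings is descent along the proper surjection $Z'\sqcup Y\to Z$ ([SGA1], IX, 4.12). Indeed, if $f$ is a closed immersion, a descent datum is the same as an object of the fiber product in (4.1). In general $Z'\times_ZZ'$ is the union of the diagonal and $Y'\times_YY'$. By the case just treated, a descent datum can be glued from its restrictions to these two closed subsets, and we get the same description.

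Finally, the three properties of functors in condition b) are stable under base change. ∎

Part (ii) applies in particular when $Z=Z'\cup Y$ is a union of two closed subsets.

**Lemma 4.2.** *Let $Z$ be a projective variety and $Y$ a closed subset. If $U=Z\setminus Y$ is smooth, affine and of pure dimension $e$, then $Y$ is $(e-1)$-connected in $Z$.*

**Proof.** We have $H^i_c(U,\Lambda)=0$ for $i<e$, by Artin's vanishing theorem and Poincaré duality.

For coverings, we add the components of $U$ one at a time, so we may assume that $U$ is irreducible and $e\ge1$. Choose a smooth affine model $U_0$ of $U$, and a proper integral compactification $Z_0$ of $U_0$ whose perfection maps to $Z$. By Goodman's theorem ([Go], Theorem 1), after blowing up outside $U_0$ we may assume that $Y_0=Z_0\setminus U_0$ is the support of an ample effective Cartier divisor. By Lemma 4.1 (ii) it is enough to treat $(Z_0,Y_0)$.

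Restriction is faithful because $Y_0\ne\emptyset$. The remaining assertions are Grothendieck's Lefschetz theorem, in the form which makes assumptions only on the complement of the ample divisor ([St], Tag 0ELB): if this complement is smooth of pure dimension $e$, restriction is fully faithful for $e\ge2$ and an equivalence for $e\ge3$. ∎

**Lemma 4.3.** *Let $T$ be a space with closed subsets $T_0,T_1$, and put $\partial T=T_0\cup T_1$. Let $q:Z\to T$ be a $\mathbf P^1$-bundle with two sections $D_1,D_2$ which agree exactly over $T_0$. Put*
$$Y=D_1\cup D_2\cup q^{-1}(T_1).$$
*Assume that $\partial T$ is $(c-1)$-connected in $T$, and that $H^i(T_0,T_0\cap T_1)=0$ for $i\le c-2$. Then $Y$ is $c$-connected in $Z$.*

**Proof.** Over $T\setminus\partial T$, the set $Z\setminus Y$ is the complement of two disjoint sections. Its direct images with compact support are constant sheaves $\Lambda$ in degrees $1$ and $2$. Over $T_0\setminus T_1$ it is the complement of one section, and there is only a constant sheaf in degree $2$. The Leray spectral sequences and the exact sequence for these two pieces give $H^i(Z,Y)=0$ for $i\le c$.

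Put $B=(D_1\cap D_2)\cup q^{-1}(T_1)$. Then $Y$ is the union of the closed subsets $D_1\cup B$ and $D_2\cup B$, whose intersection is $B$. The maps
$$Z\to T,\qquad D_i\cup B\to T,\qquad B\to\partial T$$
are proper, and each of their fibers is a point or a projective line. By Lemma 4.1, the restriction functor $\mathrm{Cov}(Z)\to\mathrm{Cov}(Y)$ is therefore the diagonal
$$\Delta:\mathrm{Cov}(T)\longrightarrow\mathrm{Cov}(T)\times_{\mathrm{Cov}(\partial T)}\mathrm{Cov}(T).$$
This functor is always faithful. If $c\ge1$, two morphisms which agree on $\partial T$ are equal, so $\Delta$ is full. If $c\ge2$, an isomorphism over $\partial T$ between two coverings of $T$ extends to $T$, so $\Delta$ is essentially surjective. ∎

## 5. A single stratum

We return to the notation of section 2 and put $e(w)=\ell(w)-d$.

**Proposition 5.1.** *For every $w\in\tilde W$, the set $X_{<w}$ is $(e(w)-1)$-connected in $X_{\le w}$.*

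For $s\in\mathbf S$ write $g\sim_sg'$ if $\mathrm{inv}(g,g')\le s$. The classes of this equivalence relation are projective lines. The map $F$ carries $\sim_s$ to $\sim_{\sigma(s)}$.

**Lemma 5.2.** *Let $y<sy$, and let $g,h\in\mathrm{Fl}$. The set*
$$\{g';\ g'\sim_sg,\ \mathrm{inv}(g',h)\le y\}$$
*is non-empty if and only if $\mathrm{inv}(g,h)\le sy$, and it is then a point or a line. If $\mathrm{inv}(g,h)=sy$, it is a point. For $g'$ in this set, $\mathrm{inv}(g,h)=sy$ if and only if $g'\ne g$ and $\mathrm{inv}(g',h)=y$. The symmetric statements hold for multiplication on the right.*

**Proof.** There is an element $v<sv$ such that, on the line through $g$, the function $\mathrm{inv}(\,\cdot\,,h)$ takes the value $v$ at one point and $sv$ at all others. By the lifting property of the Bruhat order, each of the conditions $v\le sy$ and $sv\le sy$ is equivalent to $v\le y$. All assertions follow. ∎

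**Proof of Proposition 5.1.** We use induction on $\ell(w)$. By the theorem of He and Nie ([HN], see also [H2], Theorem 2.2), one can pass from $w$ to an element $w'$ of minimal length in its $\sigma$-conjugacy class by steps $v\mapsto sv\sigma(s)$ which do not increase the length. Moreover one can arrange that
$$w'=ux,\qquad u\in W_J.\tag{5.1}$$
Here $W_J$ is finite, and $x$ is $\sigma$-straight, has minimal length in $W_Jx$, and satisfies $x\sigma(J)x^{-1}=J$.

In Step 1 we show that the assertion is unchanged under a step which preserves the length. It then remains to treat an element admitting a step which lowers the length (Step 2), and an element of the form (5.1) (Step 3).

**Step 1.** For $y\in\tilde W$ and $s\in\mathbf S$ with $y<sy$, put
$$T=\{(g_1,g_2);\ g_1\sim_sg_2,\ \mathrm{inv}(g_1,Fg_2)\le y\}.\tag{5.2}$$
Let $T_0\subset T$ be defined by $g_1=g_2$, and $T_1\subset T$ by $\mathrm{inv}(g_1,Fg_2)<y$. Put $\partial T=T_0\cup T_1$.

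By Lemma 5.2, the projection to $g_2$ is a proper map $T\to X_{\le sy}$ whose fibers are points or lines. It is bijective over $X_{sy}$, and the inverse image of $X_{<sy}$ is $\partial T$. By Lemma 4.1 it identifies the relative cohomology of the two pairs. It also identifies the categories of coverings of both members of the pairs. Hence
$$\partial T\text{ is $c$-connected in }T\iff X_{<sy}\text{ is $c$-connected in }X_{\le sy}.\tag{5.3}$$
If also $y<y\sigma(s)$, the same argument applies to the projection to $g_1$, since $F$ is an automorphism. It gives (5.3) with $y\sigma(s)$ in place of $sy$.

Now let $v$ and $sv\sigma(s)$ be distinct and of the same length. Then they are, in some order, $sy$ and $y\sigma(s)$ for an element $y$ of length $\ell(v)-1$ ([DL], Lemma 1.6.4). So the assertions for $v$ and for $sv\sigma(s)$ are equivalent.

**Step 2.** Let $w=sy\sigma(s)$ with $\ell(w)=\ell(y)+2$. With $T$ as in (5.2), put
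$$Z=\{(g,g_1,g_2);\ (g_1,g_2)\in T,\ g\sim_sg_1\}.$$
This is a $\mathbf P^1$-bundle over $T$. Its sections $D_i=\{g=g_i\}$ agree exactly over $T_0$. Define $Y$ as in Lemma 4.3.

By the induction hypothesis for $sy$ and by (5.3), the set $\partial T$ is $(e(w)-2)$-connected in $T$. The pair $(T_0,T_0\cap T_1)$ is $(X_{\le y},X_{<y})$. By the induction hypothesis for $y$, its cohomology vanishes in degrees at most $e(w)-3$. So $Y$ is $(e(w)-1)$-connected in $Z$, by Lemma 4.3.

For a point of $Z$, the successive relative positions in the sequence
$$g,\quad g_1,\quad Fg_2,\quad Fg$$
are at most $s$, $y$ and $\sigma(s)$. Hence $\mathrm{inv}(g,Fg)\le w$. Equality holds if and only if all three bounds are attained, that is, if and only if the point lies outside $Y$. Conversely, each $g\in X_w$ determines exactly one such sequence, because the lengths add. Thus the projection to $g$ is a proper map $Z\to X_{\le w}$, bijective over $X_w$, and the inverse image of $X_{<w}$ is $Y$. We conclude by Lemma 4.1 (ii).

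**Step 3.** Let $w=ux$ be as in (5.1). We may assume $X_w\ne\emptyset$. We use the description of $X_w$ given in [H1], Theorem 4.8 and its proof (comp. [HNY], section 2). The element $x$ represents $[b]$, so $e(w)=\ell(u)$. The image of $X_w$ in $\mathrm{Fl}_J$ is one orbit of the $\sigma$-centralizer $J_b(E)$ of $b$. Each fiber of $X_w$ over this orbit is the classical Deligne–Lusztig variety attached to $u$, for the reductive quotient of $P_J$ with the Frobenius $\delta=\mathrm{Ad}(x)\circ\sigma$.

This variety is smooth of pure dimension $\ell(u)$. For $v\in W_J$ we have
$$\ell(vw\sigma(v)^{-1})=\ell(vu\delta(v)^{-1})+\ell(x),$$
so $u$ has minimal length in its $\delta$-conjugacy class. The Deligne–Lusztig variety of such an element is affine ([OR], [H3], [BR]).

Bounded subsets of $J_b(E)$ are relatively compact, and stabilizers of points of $\mathrm{Fl}_J$ are open. So a projective subvariety of $X_{\le w}$ meets only finitely many of the fibers. Adding their closures, we can exhaust $X_{\le w}$ by projective varieties $Z_j$ for which $Z_j\cap X_w$ is a finite disjoint union of fibers. Apply Lemma 4.2 to each $Z_j$ and pass to the limit. ∎

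## 6. Unions of strata and parahoric subgroups

**Lemma 6.1.** *The fibers of $\mathrm{Fl}\to\mathrm{Fl}_K$ and the connected components of $\mathrm{Fl}_K$ are connected and simply connected.*

**Proof.** Fix $h\in\mathrm{Fl}$ and put $S_w=\{g;\ \mathrm{inv}(g,h)\le w\}$. If $y<sy$, the variety of pairs $g\sim_sg'$ with $g'\in S_y$ is a $\mathbf P^1$-bundle over $S_y$. By Lemma 5.2 it maps onto $S_{sy}$ with points and lines as fibers. By Lemma 4.1 (i) and induction, every $S_w$ is connected and simply connected.

The fiber through $h$ is $S_w$ for the longest element $w$ of $W_K$. Each connected component of $\mathrm{Fl}$ is a directed union of varieties $S_w$. Finally $\mathrm{Cov}(\mathrm{Fl}_K)=\mathrm{Cov}(\mathrm{Fl})$, by Lemma 4.1 (i). ∎

**Proof of Theorem 2.1.** Let first $K=\emptyset$. List the elements $w_1,w_2,\dots$ of $W_a\tau\setminus A$ in order of increasing length. The sets $A_j=A\cup\{w_1,\dots,w_j\}$ are closed, and
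$$X_{A_j}=X_{A_{j-1}}\cup X_{\le w_j},\qquad X_{A_{j-1}}\cap X_{\le w_j}=X_{<w_j}.$$
If $X_{w_j}$ is empty, then $X_{A_j}=X_{A_{j-1}}$. Otherwise $e(w_j)-1\ge c$ by (2.1). In both cases $X_{A_{j-1}}$ is $c$-connected in $X_{A_j}$, by Proposition 5.1 and Lemma 4.1 (ii). Hence $X_A$ is $c$-connected in every $X_{A_j}$.

On a projective subvariety of $\mathrm{Fl}^\tau$ the function $\mathrm{inv}(g,Fg)$ takes finitely many values. So each such subvariety lies in some $X_{A_j}$, and
$$H^i(\mathrm{Fl}^\tau,X_A)=\varprojlim H^i(X_{A_j},X_A),\qquad\mathrm{Cov}(\mathrm{Fl}^\tau)=\varprojlim\mathrm{Cov}(X_{A_j}).$$
This proves the theorem for $K=\emptyset$.

For general $K$, the pair $(\mathrm{Fl}^\tau,X_A)$ is the inverse image of $(\mathrm{Fl}^\tau_K,X_{A,K})$ under $q:\mathrm{Fl}\to\mathrm{Fl}_K$. By Lemmas 6.1 and 4.1 (i), the two pairs have the same categories of coverings. The map $q$ is a bundle of flag varieties with connected structure group. So the sheaves $R^jq_*\Lambda$ are constant and free, and $q_*\Lambda=\Lambda$. If $i$ is minimal with $H^i(\mathrm{Fl}_K^\tau,X_{A,K})\ne0$, the Leray spectral sequence shows that this group equals $H^i(\mathrm{Fl}^\tau,X_A)$. Hence $i>c$. ∎

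## 7. The supersingular locus

Let $E=\mathbf Q_p$, $G=\mathrm{GSp}_{2g}$ with $g\ge2$, and $\mu=(1^g,0^g)$. Let $b$ be basic and $K$ hyperspecial. By Dieudonné theory, $X(\mu,b)_K$ is the perfection of the reduced supersingular Rapoport–Zink space ([Zh], section 3.2).

**Proof of Theorem D.** By Theorem 2.1 and Proposition 3.3, the space $X(\mu,b)_K$ is $g$-connected in $\mathrm{Fl}_K$. So $\mathcal M^0$ is $g$-connected in one connected component $\mathrm{Gr}^0$ of $\mathrm{Fl}_K$, and it is simply connected by Lemma 6.1. The space $\mathrm{Gr}^0$ is isomorphic to the affine Grassmannian of $\mathrm{Sp}_{2g}$. It is paved by Schubert cells, and by Bott's formula its Poincaré series is
$$\prod_{j=1}^g\big(1-z^{2(2j-1)}\big)^{-1}.$$
This proves (i).

Let $H$ be the unitary group of the definite hermitian form in $g$ variables over the quaternion algebra over $\mathbf Q$ ramified at $p$ and $\infty$. By the uniformization theorem ([RZ], Theorem 6.30), the map $\mathcal M^0\to S^0$ is an étale torsor under a torsion-free $p$-arithmetic subgroup $\Gamma$ of $H(\mathbf Q)$. So a finite étale covering of $S^0$ is the same as a $\Gamma$-equivariant finite étale covering of $\mathcal M^0$. By (i) this is the same as a finite $\Gamma$-set. Hence $\pi_1(S^0)=\hat\Gamma$.

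For the Betti numbers, fix a prime $l\ne p$ and consider the spectral sequence
$$H^i\big(\Gamma,H^j(\mathcal M^0,\mathbf Z/l^m)\big)\Longrightarrow H^{i+j}(S^0,\mathbf Z/l^m).$$
For $j<g$ the coefficient group is $H^j(\mathrm{Gr}^0,\mathbf Z/l^m)$. The action of $\Gamma$ on it is trivial, because $\mathrm{Sp}_{2g}(L)$ is generated by parahoric subgroups and these are connected.

The group $\Gamma$ is a torsion-free cocompact lattice in $H(\mathbf Q_p)$, which has rank $\lfloor g/2\rfloor$. So the terms with $j<g$ are finite, and we may pass to $\mathbf Q_l$-coefficients in this range. By the theorem of Garland and Casselman ([BW], Chapter XIII), $H^i(\Gamma,\mathbf Q_l)=0$ for $0<i<\lfloor g/2\rfloor$. Therefore $H^i(S^0,\mathbf Q_l)=H^i(\mathrm{Gr}^0,\mathbf Q_l)$ for $i\le\lfloor g/2\rfloor-2$. ∎

**Remark 7.1.** For $g\ge4$ the group $H(\mathbf Q_p)$ has rank at least $2$, and $\Gamma$ has the congruence subgroup property ([PlR], section 9.5, and [PrR]). Theorem D then says that every connected finite étale covering of $S^0$ is dominated by one obtained by raising the level away from $p$.
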